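\documentclass[11pt,a4paper,oneside,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}[section]
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[The Lorentzian Calder\'on problem]{The Lorentzian Calder\'on problem in generic and stationary geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the recovery of a smooth time-dependent Lorentzian metric from measurements for the linear wave equation, when the metric is known before time zero. If the spatial slices are compact, we prove that a generic metric is determined among all smooth metrics, up to isometry, in the whole region from which signals reach the observer. Sources and receivers may be confined to a neighborhood of one worldline. We also prove uniqueness, without compactness, for every stationary metric and every real-analytic metric, the competing metric being merely smooth. There are no conditions on curvature, conjugate points, convexity or trapping, and no ray transform is inverted.
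\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

The anisotropic Calder\'on problem asks whether boundary measurements for the Laplace--Beltrami operator determine a metric up to isometry. In dimensions three and higher, the main results for smooth Riemannian metrics long concerned transversally anisotropic manifolds. These lie in a product $\R \times M_0$, and the geodesic X-ray transform on $M_0$ had to be injective \cite{DKSaU, DKLS}. Dos Santos Ferreira, Kurylev, Lassas, Liimatainen and Salo \cite{DKLLS} proposed to avoid this transform by localizing at points where geodesics intersect. They recovered singularities in the linearized problem, and raised the question of smooth perturbations of an analytic background. The linearized problem at analytic backgrounds has since been settled \cite{KLS, BLU}, and a solution of the nonlinear Riemannian problem has been announced \cite{OAI}.

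Much less is known in Lorentzian signature, where one has a wave equation with time-dependent coefficients. The boundary control method \cite{BK} applies to time-independent coefficients, and it extends to pairs of operators that are both analytic in time \cite{Es07, Es17}. For smooth time-dependent coefficients, a potential can be recovered on a known spacetime that satisfies curvature bounds or is close to Minkowski space \cite{AFO22, AFO25}. For unknown metrics, Oksanen, Rakesh and Salo \cite{ORS} proved that the Minkowski metric is determined among its globally hyperbolic, compactly supported perturbations. Their later work concerns metrics close to the Minkowski metric; see the account in \cite{Lin}.

In this article we prove global uniqueness for generic smooth Lorentzian metrics that are known before time zero. We also prove it for all analytic metrics and all stationary metrics. The latter include the Lorentzian counterparts $-dt^2 + g_0$ of transversally anisotropic metrics, with no restriction on $g_0$. In every case the second metric is smooth and time-dependent, and need not be close to the first.

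We turn to the precise formulation. Let $\Sigma$ be a connected manifold without boundary, of dimension $n \geq 2$. Put $M = \R \times \Sigma$, let $t$ be the first coordinate, and write $M_- = \{ t < 0 \}$. Let $\cP$ be the set of operators
\[
P = \Box_g + q, \qquad \Box_g = \mathrm{div}_g \, \mathrm{grad}_g,
\]
where $q$ is smooth and real, and $g$ is a smooth metric of signature $(-,+,\ldots,+)$ for which the level sets of $t$ are spacelike Cauchy surfaces. Time is oriented so that $t$ increases to the future. Let $\cP_0$ be the subset where $q = 0$. We write $G^{\pm}$ for the retarded and advanced solution operators, and $I^{\pm}$, $J^{\pm}$ for chronological and causal futures and pasts. The measurements in an open set $V \subset M$ are given by
\[
L_V \phi = G^+ \phi|_V, \qquad \phi \in C_c^{\infty}(V \cap M_-).
\]
Thus sources act only before time zero, while the observation continues afterwards. An index $j$ will refer to the operator $P_j$.

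\begin{question} \label{question_main}
Suppose that $P_1 = P_2$ in $M_- \cup V$ and that $L_{V,1} = L_{V,2}$. Do $P_1$ and $P_2$ agree in the past of $V$, up to a change of coordinates and a conformal gauge?
\end{question}

Timelike curves will be compact, piecewise $C^1$ and future directed. A \emph{deformation} is a family $\lambda_{\sigma}$, $0 \leq \sigma \leq 1$, of timelike curves, continuous in the uniform topology, whose one-sided tangent directions stay in a compact set of timelike directions.

\begin{definition} \label{def_obs}
An open set $V \subset M$ is an \emph{observation set} for $g$ if the following hold.
\begin{enumerate}
\item[(a)] Every point of $V$ is the endpoint of a timelike curve in $V$ starting in $M_-$.
\item[(b)] For some $t_0 < 0$, every point of $\{ t = t_0 \}$ lies on a timelike curve that can be deformed to a curve in $V$, with the endpoints staying in $V \cap M_-$.
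\end{enumerate}
\end{definition}

Condition (b) is automatic if $M_- \subset V$. For another example, fix a complete Riemannian metric on $\Sigma$, and call $\p_t$ \emph{uniformly timelike} if there is $\eps > 0$ such that $\p_t + \theta$ is timelike for all $\theta \in T\Sigma$ with $\abs{\theta} \leq \eps$. In this case $V = \R \times O$ is an observation set whenever $O$ is open and nonempty and $\Sigma \setminus O$ is compact. Indeed, one travels from $O$ to a given point and back at speed $\eps$, and then shortens the excursion. Here $I^-(V) = M$. If $\Sigma$ is compact, $O$ may be an arbitrarily small ball.

\begin{definition} \label{def_rigid}
An operator $P_1 \in \cP$ is \emph{rigid} if the following holds for every observation set $V$ for $g_1$ and every $P_2 \in \cP$ as in Question \ref{question_main}. There are a diffeomorphism
\[
F: M_- \cup I_2^-(V) \to M_- \cup I_1^-(V)
\]
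and a smooth function $c > 0$, with $F = \id$ and $c = 1$ in $M_- \cup V$, such that
\begin{equation} \label{gauge}
F^* g_1 = c^{\frac{4}{n-1}} g_2, \qquad q_2 = c^{\frac{4}{n-1}} F^* q_1 - c^{-1} \Box_{g_2} c.
\end{equation}
\end{definition}

The transformations \eqref{gauge} preserve the data, and by finite speed of propagation no larger region can be recovered. If $q_1 = q_2 = 0$, then $\Box_{g_2} c = 0$. This forces $c = 1$, so $F$ is an isometry.

Our first main result answers Question \ref{question_main} for generic operators.

\begin{thm} \label{thm_generic}
Let $\Sigma$ be compact. The rigid operators form a residual, and hence dense, subset of $\cP$ and of $\cP_0$. This holds both for the Whitney $C^{\infty}$ topology and for the topology of locally uniform convergence of all derivatives.
\end{thm}

The second result gives an explicit sufficient condition.

\begin{definition} \label{def_uc}
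An operator $P \in \cP$ has \emph{property (UC)} if every $C^2$ solution of $Pw = 0$ that vanishes on one side of a smooth timelike hypersurface, near one of its points, vanishes in a neighborhood of that point.
\end{definition}

Operators with real-analytic coefficients have property (UC), by Holmgren's theorem \cite[Theorem 8.6.5]{Ho}. So do operators whose coefficients are smooth in space and analytic in $t$, provided that $\p_t$ is timelike \cite{Ta95, RZ, Ta99}. This covers all smooth stationary operators with timelike $\p_t$.

\begin{thm} \label{thm_uc}
Every operator in $\cP$ with property (UC) is rigid.
\end{thm}

\begin{remark}
Nothing is assumed about unique continuation for $P_2$. This is what allows us to pass from Theorem \ref{thm_uc} to Theorem \ref{thm_generic}. We do not prove that every smooth operator is rigid, and we do not treat metrics that are unknown for all negative times.
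\end{remark}

The theorems apply to the usual boundary measurements. Let $\Omega$ be a relatively compact smooth domain with $\overline{\Omega} \neq \Sigma$. Let $\Lambda_g$ be the Dirichlet-to-Neumann map on $\R \times \p\Omega$, defined by solutions of $\Box_g u = 0$ in $\R \times \Omega$ that vanish in the far past.

\begin{cor} \label{cor_dn}
Let $\Box_{g_1}, \Box_{g_2} \in \cP_0$, let $\p_t$ be uniformly timelike for both metrics, and let $g_1 = g_2$ outside $(0,\infty) \times \Omega$. Suppose that $\Box_{g_1}$ is rigid, as it is when $g_1$ is analytic, stationary, or generic as in Theorem \ref{thm_generic}. If $\Lambda_{g_1} = \Lambda_{g_2}$, then $g_2 = F^* g_1$ for a diffeomorphism $F$ of $\R \times \overline{\Omega}$ that fixes the boundary.
\end{cor}

Here is an outline of the proof. Each solution $u$ of $P_1 u = 0$ determines a solution $Tu$ of the second equation with the same past. We wish to show that
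\[
Tu(y) = c(y) \, u(F(y)).
\]
The functional $u \mapsto Tu(y)$ is represented by a solution $u_y$ of the \emph{first} equation. Where the two media are known to agree, and in $V$, this solution vanishes outside the $g_2$-light cone of $y$. We take $y$ near an earliest point at which agreement is not yet known. That point is joined to the observer by a null geodesic without cut points, whatever the geometry is elsewhere. Unique continuation near this geodesic splits the support of $u_y$ into a past part and a future part. A causality argument shows that the two parts have at most one point in common. It follows that $u_y$ is generated by a point source, and the location of the source is $F(y)$. Theorem \ref{thm_generic} follows by a Baire category argument, because the proof needs only finitely many derivatives of $P_2$.

Several ingredients come from earlier work. Lemma \ref{lemma_tube} is a form of the timelike tube theorem \cite{Bo, SW}. Solutions with Cauchy data supported at a point are used in \cite{AFO22}, and the identification of points through values of solutions is the basis of the Poisson embedding method \cite{LLS}. Advancing along earliest light rays is familiar from the work of Kurylev, Lassas and Uhlmann \cite{KLU} on \emph{nonlinear} wave equations. Causal geometry and unique continuation are also combined in \cite{ORS}, where far fewer measurements are needed than here. Density of analytic metrics was used by Stefanov and Uhlmann \cite{SU} to obtain generic results in tensor tomography. To our knowledge, the focusing argument in Section \ref{sec_focus} and the two theorems are new.

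The article is arranged as follows. Section \ref{sec_flat} illustrates the focusing argument in Minkowski space. Section \ref{sec_points} studies point values of solutions, and Section \ref{sec_tube} gives the consequences of property (UC) that we need. Section \ref{sec_focus} contains the main step. The theorems and the corollary are proved in Section \ref{sec_recovery}. The proofs of three standard facts are given in the Appendix.

\section{Flat spacetimes} \label{sec_flat}

This section is informal and is not used later. Let $g_1$ be the Minkowski metric. Suppose that $w$ is a wave whose front is the envelope of the null planes $x' \cdot \theta - t = h(\theta)$, for $\theta$ in an open subset of $S^{n-1}$. Suppose also that $w$ vanishes behind the incoming front at very early times, and ahead of the outgoing front at very late times. For $x = (t,x')$ put
\[
e_x(\theta) = x' \cdot \theta - t - h(\theta).
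\]
If $e_x$ takes a negative value, then $x$ lies in the future of the first region. If it takes a positive value, then $x$ lies in the past of the second. When both occur, $x$ lies on a timelike curve joining the two regions, and unique continuation should give $w = 0$ near $x$.

Thus $e_x \geq 0$ or $e_x \leq 0$ at each point of the support. Along a ray of the front, the first inequality holds at early times and the second at late times. Both hold at some point of the ray, and there $h(\theta) = x' \cdot \theta - t$. In other words, the front is a light cone. Section \ref{sec_focus} carries out this argument in a general spacetime.

\section{Point values of solutions} \label{sec_points}

In Sections \ref{sec_points}--\ref{sec_focus} we take $P_1 \in \cP$. The operator $P_2$ is of the same type, except that its coefficients are only $C^k$ with $k_0 \leq k \leq \infty$. We assume that $P_1 = P_2$ in $M_-$. The number $k_0 = k_0(n)$ is so large that energy estimates hold for Cauchy data in $H^m \times H^{m-1}$ for $1 \leq m \leq n+10$, and that Gaussian beams can be constructed.

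We write $x \leq_j x'$ if $x' \in J_j^+(x)$ and $x \ll_j x'$ if $x' \in I_j^+(x)$, and we put $J_j = J_j^+ \cup J_j^-$. We use basic causality theory freely \cite{BEE}. In particular, $\leq_j$ is a closed relation, and $J_j^-(x) \cap \{ t \geq t' \}$ is compact and upper semicontinuous in $x$. A \emph{past set} is a set that contains the causal past of each of its points.

Let $E_j = G_j^+ - G_j^-$. Fix a smooth function $\chi_0(t)$ equal to $0$ for $t \leq -2$ and to $1$ for $t \geq -1$. For solutions $u,w$ of the $j$th equation with compactly supported Cauchy data, put $\omega(w,u) = \int w \, [P_j,\chi_0] u \,dV_j$. Then (see \cite{BGP})
\begin{equation} \label{wronskian}
u = E_j [P_j,\chi_0] u, \qquad \omega(w, E_j \phi) = \int w \phi \,dV_j.
\end{equation}
The form $\omega$ is antisymmetric and nondegenerate. It is computed in $M_-$, so it is the same for both equations. We also need the following fact, proved in the Appendix.

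\begin{lemma} \label{lemma_kernel}
The support of the Schwartz kernel of $E_j$ consists of causally related pairs of points, and it contains every pair joined by a null geodesic.
\end{lemma}

Let $\cS$ be the space of solutions of $P_1 u = 0$ with Cauchy data in $C_c^{\infty}$. For $u \in \cS$, let $Tu$ be the solution of
\[
P_2 Tu = 0 \text{ in } M, \qquad Tu = u \text{ in } M_-.
\]
By prescribing Cauchy data on the slice through a point, we see that the $2$-jets of elements of $\cS$ at that point fill the hyperplane defined by the equation. The same is true for the functions $Tu$, since their Cauchy data are dense in $H^{n+10} \times H^{n+9}$. In particular, every point has a neighborhood in which $w_0 \neq 0$ and $w_1/w_0, \ldots, w_{n+1}/w_0$ are coordinates, for suitable $w_i \in \cS$. We call such a neighborhood a \emph{solution chart}.

We say that $x$ is a \emph{partner} of $y$ if there is a number $c$, necessarily nonzero, with
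\[
Tu(y) = c \, u(x) \qquad \text{for all } u \in \cS.
\]
A point has at most one partner in each solution chart. It may have several in $M$, since waves can refocus perfectly.

\begin{lemma} \label{lemma_conformal}
Let $O$ be open, and let $F(y)$ be a partner of $y$, with factor $c(y)$, for each $y \in O$. Suppose that $F$ is continuous or takes its values in one solution chart. Then $F$ and $c$ are as regular as the functions $Tu$, and $F$ is a conformal local diffeomorphism. If $O$ is connected and contains $M_-$, and $F = \id$ in $M_-$, then $c > 0$ and \eqref{gauge} holds.
\end{lemma}

\begin{proof}
In a solution chart we have $(w_i/w_0) \circ F = Tw_i/Tw_0$ and $c = Tw_0/(w_0 \circ F)$. This gives the regularity. The differentials $d(Tu/Tw_0) = F^* d(u/w_0)$ span the cotangent space, so $F$ is a local diffeomorphism. The two equations now define corresponding hyperplanes of $2$-jets. Hence there is a nonvanishing function $\kappa$ with
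\[
P_2(c \, f \circ F) = \kappa \, c \, (P_1 f) \circ F
\]
for all functions $f$. The second order terms give $F^* g_1 = \kappa g_2$, and $\kappa > 0$ because $n \geq 2$. The first order terms show that $\kappa^{(n-1)/2} c^{-2}$ is locally constant. The zeroth order terms give $q_2 = \kappa F^* q_1 - c^{-1} \Box_{g_2} c$. Finally, if $F = \id$ in $M_-$, then $c = \kappa = 1$ there.
\end{proof}

\begin{definition} \label{def_match}
A \emph{match} is a pair $(W,F)$, where $W \supset M_-$ is an open past set for $g_2$, the map $F: W \to M$ is continuous, $F = \id$ in $M_-$, and $F(y)$ is a partner of $y$ for all $y \in W$.
\end{definition}

\begin{lemma} \label{lemma_match}
If $(W,F)$ is a match, then $F$ is a diffeomorphism onto an open past set for $g_1$, and
\[
F(J_2^-(y)) = J_1^-(F(y)), \qquad F(I_2^-(y)) = I_1^-(F(y)), \qquad y \in W.
\]
Two matches agree on their common domain, so there is a maximal match.
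\end{lemma}

\begin{proof}
The set $W$ is connected, so $F$ is conformal and preserves time orientation. It fixes the points of $W$ with $t = 0$, and therefore maps $W \setminus M_-$ into $\{ t \geq 0 \}$.

Let $\beta$ be a past directed $g_1$-causal curve from $F(y)$ to a point of $M_-$. Its lift through $F$, starting at $y$, is past directed and causal. While the lift has $t \geq 0$ it stays in the compact subset $J_2^-(y) \cap \{ t \geq 0 \}$ of $W$, and in $M_-$ it coincides with $\beta$. So the lift exists along all of $\beta$ and has the same final point as $\beta$. This proves the two identities. If $F(y) = F(y')$, then the lifts from $y$ and from $y'$ have the same final point, so $y = y'$.

The set where two matches agree is closed in their common domain. It is open, since partners are unique in solution charts. The common domain is connected and contains $M_-$, so the matches agree on all of it.
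\end{proof}

For $y \in M$ we define a distribution $u_y$ by
\[
u_y(\phi) = (T E_1 \phi)(y), \qquad \phi \in C_c^{\infty}(M).
\]
Since $E_1 P_1 \phi = 0$, it solves $P_1 u_y = 0$. By \eqref{wronskian},
\begin{equation} \label{uy_represents}
Tu(y) = u_y([P_1,\chi_0] u), \qquad u \in \cS.
\end{equation}

\begin{lemma} \label{lemma_sources}
Let $O$ and $F$ be as in Lemma \ref{lemma_conformal}, with $F$ injective. For $\phi \in C_c^{\infty}(F(O))$, define $\tilde{\phi}$ by $\tilde{\phi} \,dV_2 = c^{-1} F^*(\phi \,dV_1)$. Then $T E_1 \phi = E_2 \tilde{\phi}$. In particular, $u_y = 0$ in $F(O \setminus J_2(y))$ for every $y \in M$.
\end{lemma}

\begin{proof}
For all $u \in \cS$ we have
\[
\omega(Tu, T E_1 \phi) = \omega(u, E_1 \phi) = \int u \phi \,dV_1 = \int (Tu) \tilde{\phi} \,dV_2 = \omega(Tu, E_2 \tilde{\phi}).
\]
This proves the first claim. The second follows from Lemma \ref{lemma_kernel}.
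\end{proof}

\section{Unique continuation along timelike curves} \label{sec_tube}

In this section and the next we add the following assumptions:
\begin{equation} \label{standing}
\begin{gathered}
P_1 \text{ has property (UC)}, \qquad V \text{ satisfies Definition \ref{def_obs}(b)}, \\
P_1 = P_2 \text{ in } V, \qquad L_{V,1} = L_{V,2}.
\end{gathered}
\end{equation}
Distances are measured in a fixed complete Riemannian metric on $M$. The next lemma is proved in the Appendix.

\begin{lemma} \label{lemma_tube}
Let $\lambda_{\sigma}$ be a deformation of $g_1$-timelike curves, and let $\eps > 0$ be sufficiently small, depending only on the deformation. Suppose that a $C^2$ solution of $P_1 w = 0$ vanishes in the $\eps$-neighborhood of $\lambda_0$ and of the endpoints of all the curves. Then it vanishes in the $\eps$-neighborhood of every $\lambda_{\sigma}$.
\end{lemma}

\begin{lemma} \label{lemma_V}
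We have $Tu = u$ in $V$ for all $u \in \cS$. Thus every point of $V$ is its own partner.
\end{lemma}

\begin{proof}
Let $\phi \in C_c^{\infty}(V \cap M_-)$. Then $G_1^- \phi = G_2^- \phi$ everywhere, and $G_1^+ \phi = G_2^+ \phi$ in $M_- \cup V$. So the claim holds for $u = E_1 \phi$.

Fix $\rho \in C_c^{\infty}(V)$, and let $w$ be the solution of $P_1 w = 0$ that equals $E_2 \rho - E_1 \rho$ in $M_-$. By \eqref{wronskian},
\[
\omega(u,w) = \int (Tu - u) \rho \,dV_1, \qquad u \in \cS.
\]
Taking $u = E_1 \phi$ shows that $w = 0$ in $V \cap M_-$. By Definition \ref{def_obs}(b) and Lemma \ref{lemma_tube}, $w$ vanishes near $\{ t = t_0 \}$. Hence $w = 0$, which proves the claim.
\end{proof}

\begin{lemma} \label{lemma_vanishing}
Let $(W,F)$ be a match, let $y \in M$, and put
\[
Z_y = F(W \setminus J_2(y)) \cup (V \setminus J_2(y)).
\]
Then $u_y = 0$ in $Z_y$. Moreover, $u_y$ vanishes near every $g_1$-timelike curve that can be deformed to a curve in $Z_y$ with the endpoints staying in $Z_y$.
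\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lemma_sources}, applied to $F$ on $W$ and to the identity on $V$. For the second, let $\rho$ be a test function supported near $y$, and put $w = \int \rho(y') u_{y'} \,dV_2(y')$. This is the $C^2$ solution of $P_1 w = 0$ that equals $-E_2 \rho$ in $M_-$. The relation $\leq_2$ is closed. Thus, for any compact subset of $Z_y$, the function $w$ vanishes in a fixed neighborhood of that subset once $\supp(\rho)$ is small. By Lemma \ref{lemma_tube} it vanishes in a fixed neighborhood of the given curve. Now let $\rho$ tend to the Dirac measure at $y$.
\end{proof}

\section{Focusing of null geodesics} \label{sec_focus}

The purpose of this section is to prove the following result.

\begin{prop} \label{prop_main}
Assume \eqref{standing}, and let $\mu: [0,1] \to V$ be a timelike curve starting in $M_-$. Then the maximal match $(W,F)$ satisfies $\mu([0,1]) \subset W$ and $F \circ \mu = \mu$.
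\end{prop}

\subsection{An earliest point outside the match}
Write $W_1 = F(W)$. The set of $s$ with $\mu(s) \in W$ is a relatively open interval containing $0$. On this interval $F(\mu(s)) = \mu(s)$. Indeed, the identity holds at $s = 0$, and the set where it holds is closed and, by Lemma \ref{lemma_V}, open.

Suppose that $\mu$ leaves $W$, and let $b_0 = \mu(s_0)$ be its first point outside $W$. By Lemma \ref{lemma_match},
\begin{equation} \label{past_b0}
I_2^-(b_0) \subset W, \qquad F(I_2^-(b_0)) = I_1^-(b_0).
\end{equation}
Choose a point $p$ of the compact set $J_2^-(b_0) \setminus W$ at which $t$ is smallest. Then
\begin{equation} \label{p_minimal}
p \notin W, \qquad J_2^-(p) \setminus \{p\} \subset W.
\end{equation}

\begin{lemma} \label{lemma_p1}
There is $p_1 \in J_1^-(b_0) \setminus W_1$ such that $F(y) \to p_1$ as $y \to p$ in $W$. Setting $F(p) = p_1$ gives a homeomorphism $J_2^-(p) \to J_1^-(p_1)$. Moreover, $p_1 = b_0$ if and only if $p = b_0$.
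\end{lemma}

\begin{proof}
Let $y(\tau)$, $\tau \uparrow 1$, be a future directed $g_2$-timelike curve ending at $p$. Its image is a timelike curve in $J_1^-(b_0)$, so it has an endpoint $p_1 \leq_1 b_0$. Lemma \ref{lemma_match} gives
\begin{equation} \label{past_p}
F(I_2^-(p)) = I_1^-(p_1).
\end{equation}
If $p_1 \in W_1$, then $y(\tau) \to F^{-1}(p_1)$ and so $p \in W$, which is false. Points are determined by their chronological pasts, so \eqref{past_b0} and \eqref{past_p} prove the last claim.

Suppose that $y_i \to p$ in $W$, while $F(y_i)$ stays outside a small ball around $p_1$. Choose $\tau_i \to 1$ so slowly that $y(\tau_i) \ll_2 y_i$. Timelike curves from $y(\tau_i)$ to $y_i$ lie in $W$ and shrink to $p$. They contain points $\tilde{y}_i$ that $F$ maps to the boundary of the ball. Along a subsequence $F(\tilde{y}_i) \to x$, where $p_1 \leq_1 x$ and $x \neq p_1$. Any $x' \ll_1 x$ satisfies $x' \ll_1 F(\tilde{y}_i)$ for large $i$. Hence $x' = F(y')$ with $y' \leq_2 p$, and \eqref{past_p} gives $x' \leq_1 p_1$. It follows that $x \leq_1 p_1$, a contradiction. This proves that $F(y) \to p_1$.

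The extended map is continuous, injective and proper on $J_2^-(p)$. By \eqref{past_p} its image is the closure of $I_1^-(p_1)$, which is $J_1^-(p_1)$.
\end{proof}

The main step is the next lemma.

\begin{lemma} \label{lemma_key}
Let $U$ be a neighborhood of $p_1$. Every $y \notin W$ that is sufficiently close to $p$ has a partner in $U$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_main}, given Lemma \ref{lemma_key}]
Take $U$ to be a solution chart. By Lemmas \ref{lemma_p1} and \ref{lemma_key}, every $y$ in an open neighborhood $U_2$ of $p$ has a unique partner in $U$, and this partner is $F(y)$ if $y \in W$. By Lemma \ref{lemma_conformal}, we obtain a continuous extension of $F$ to $W \cup U_2$. The set
\[
W' = \{ y : J_2^-(y) \subset W \cup U_2 \}
\]
is an open past set. It contains $W$, and by \eqref{p_minimal} it contains $p$. This contradicts the maximality of $W$.
\end{proof}

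If $p = b_0$, then $p_1 = b_0$, and Lemma \ref{lemma_key} follows from Lemma \ref{lemma_V}. From now on we assume that $p \neq b_0$.

\subsection{Light cones near a null geodesic}
Choose $s_1 < s_0$ so that $t_1 = t(\mu(s_1))$ is larger than both $t(p)$ and $t(p_1)$. Let $V_0$ be the set of points reached from $\mu(s_1)$ by timelike curves in $V$. It is an open neighborhood of $b_0$.

\begin{lemma} \label{lemma_order}
Let $y' \in W$, with $t(y') < t_1$ and $t(F(y')) < t_1$, and let $b' \in V_0$. If $y' \ll_2 b'$, then $F(y') \ll_1 b'$.
\end{lemma}

\begin{proof}
If $y' \leq_2 \mu(s_1)$, then $F(y') \leq_1 \mu(s_1) \ll_1 b'$. Otherwise, a timelike curve in $V$ from $\mu(s_1)$ to $b'$ meets $\p J_2^+(y')$ at a point $e \neq b'$. By Lemma \ref{lemma_kernel}, the pair $(e,y')$ lies in the support of the kernel of $E_2$. Lemmas \ref{lemma_sources} and \ref{lemma_V} give $E_1 \phi = E_2 \tilde{\phi}$ in $V$ for $\phi \in C_c^{\infty}(W_1)$. So $(e,F(y'))$ lies in the support of the kernel of $E_1$. Since $t(F(y')) < t(e)$, we obtain $F(y') \leq_1 e \ll_1 b'$.
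\end{proof}

We have $p_1 \in J_1^-(b_0) \setminus I_1^-(b_0)$ by \eqref{past_b0}. So $p_1$ is joined to $b_0$ by an achronal $g_1$-null geodesic. Choose points $b$ and $b^+$ of this geodesic in $V_0$, with $b$ before $b^+$ and $b^+$ before $b_0$. The points $p_1$ and $b^+$ are not conjugate, and no second null geodesic joins them, since either event would imply $p_1 \ll_1 b_0$. Therefore $p_1$ is not the past cut point of $b^+$ \cite[Chapter 9]{BEE}. The geodesic ending at $b^+$ thus remains achronal when it is extended slightly to the past of $p_1$.

Choose a point $a$ in the interior of this extension, close to $p_1$, and let $\gamma$ be the segment from $a$ to $b$. By Lemma \ref{lemma_p1} and \eqref{past_b0},
\begin{equation} \label{known_parts}
a \in J_1^-(p_1) \setminus \{p_1\} \subset W_1, \qquad I_1^-(b) \subset W_1.
\end{equation}
Let $H \subset W_1$ be a small hypersurface through $a$, transversal to $\gamma$. We take coordinates $(v,z) \in \R \times \R^{n-1}$ on $H$, centered at $a$, with $\p_v$ timelike and future directed. The following lemma is proved in the Appendix.

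\begin{lemma} \label{lemma_segment}
The segment $\gamma$ has a neighborhood $N$ with the following properties.
\begin{enumerate}
\item[(a)] Any $x,x' \in N$ are joined by a $g_1$-geodesic $\gamma_{x,x'}$ that depends smoothly on $(x,x')$ and is a part of $\gamma$ when $x,x' \in \gamma$. One has $x \ll_1 x'$ exactly when $\gamma_{x,x'}$ is future timelike, and $x \leq_1 x'$ exactly when it is future causal or constant.
\item[(b)] If $H$ is small and $x$ is near $p_1$ or near $b$, then
\[
J_1^-(x) \cap H = \{ v \leq \varphi_x(z) \}, \qquad I_1^-(x) \cap H = \{ v < \varphi_x(z) \},
\]
where $\varphi_x(z)$ is smooth in $(x,z)$. For $x$ near $p_1$, the restriction of $\varphi_x$ to a neighborhood of $z=0$ determines $x$.
\item[(c)] The function $\varphi_b - \varphi_{p_1}$ has a nondegenerate minimum, equal to $0$, at $z = 0$.
\end{enumerate}
\end{lemma}

By Lemma \ref{lemma_p1}, we may take $a$ so close to $p_1$ that $F^{-1}(a)$ lies in a small normal neighborhood of $p$. Near $F^{-1}(a)$, the past light cone of any $y$ close to $p$ is then a regular null hypersurface. Thus, for small $H$,
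\begin{equation} \label{psi}
F(J_2^-(y) \cap W) \cap H = \{ v \leq \psi_y(z) \},
\end{equation}
where $\psi_y$ depends continuously on $y$ in the $C^2$ norm. Lemma \ref{lemma_p1} shows that $\psi_p = \varphi_{p_1}$. We may assume that $t < t_1$ on $H$ and on $F^{-1}(H)$.

We now make four choices, in the following order.

\medskip
\noindent {\bf (1)} Fix $r > 0$ so that $\varphi_b - \varphi_{p_1}$ has positive definite Hessian for $\abs{z} \leq r$.

\medskip
\noindent {\bf (2)} Fix $b'' \ll_1 b$ close to $b$, and then an open neighborhood $V' \subset V_0$ of $b$. We require that $\gamma_{b'',b'}$ is a timelike curve in $V_0$ for all $b' \in V'$. We also require that, for $b' \in V'$ and $y$ near $p$,
\begin{equation} \label{convexity}
\varphi_{b'} - \psi_y \text{ is convex on } \{ \abs{z} \leq r \}, \qquad \varphi_{b''} > \psi_y \text{ on } \{ \abs{z} = r \}.
\end{equation}
These conditions hold by (1) and continuity.

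\medskip
\noindent {\bf (3)} Fix $0 < r' < r$, and shrink $U$ to a small open neighborhood of $p_1$. We require the following for $x \in U$ and $\abs{z} \leq r'$. The null geodesic from $a' = (\varphi_x(z),z)$ through $x$ continues, as $\gamma_{a',b'}$, to a point $b' \in V'$. This holds for $x = p_1$ and $z = 0$, and so also nearby. The sets $H$, $U$ and $V'$ are taken small enough that all geodesics used below lie in $N$.

\medskip
\noindent {\bf (4)} Fix an open neighborhood $U' \Subset U$ of $p_1$. Finally, let $y \notin W$ be sufficiently close to $p$, and in particular let $t(y) < t_1$.

\medskip
Since $W$ is a past set and $y \notin W$, the set $J_2^+(y)$ does not meet $W$. Also, $J_2^-(y)$ does not meet $V_0$. Define
\begin{align*}
S &= \supp(u_y), \\
S^- &= \{ x \in U : \varphi_x \leq \psi_y \text{ on } \{ \abs{z} \leq r \} \}, \\
S^+ &= \{ x \in U : J_1^+(x) \cap V' \subset J_2^+(y) \}.
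\end{align*}
The set $V' \setminus J_2^+(y)$ is open. Hence $x \in U$ lies outside $S^+$ exactly when $x \ll_1 b'$ for some $b'$ in this set. In particular, both $S^-$ and $S^+$ are closed in $U$.

\subsection{The support of $u_y$}

\begin{lemma} \label{lemma_split}
We have $S \cap U \subset S^- \cup S^+$.
\end{lemma}

\begin{proof}
Let $x \in U \setminus (S^- \cup S^+)$. There are a point $a' = (v,z) \in H$, with $\abs{z} < r$ and $v > \psi_y(z)$, and a point $b' \in V' \setminus J_2^+(y)$, such that
\[
a' \ll_1 x \ll_1 b'.
\]
Both $a'$ and $b'$ lie in $Z_y$. We deform the broken timelike geodesic $\gamma_{a',x} \cup \gamma_{x,b'}$ in three stages.

First we slide the break point back along $\gamma_{a',x}$ to $a'$. It stays in $I_1^-(b')$, so all the curves are timelike by Lemma \ref{lemma_segment}(a). We arrive at $\gamma_{a',b'}$.

Next we move $a'$. The convex function $\varphi_{b'} - \psi_y$ is positive at $z$. It is therefore positive along some line segment from $z$ to the sphere $\abs{z} = r$. We move $a'$ over this segment, keeping $\psi_y < v < \varphi_{b'}$. By \eqref{convexity} we can end at a point $a''$ with $\psi_y < v < \varphi_{b''}$. During this motion the geodesic to $b'$ remains timelike, and its initial point remains in $Z_y$.

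Finally we move $b'$ back along $\gamma_{b'',b'}$ to $b''$. Since $a'' \ll_1 b''$, the geodesic from $a''$ remains timelike. The curve $\gamma_{b'',b'}$ lies in $V$, so it is also $g_2$-timelike. As $b' \notin J_2^+(y)$, it avoids $J_2^+(y)$. The final point thus remains in $Z_y$.

The resulting curve $\gamma_{a'',b''}$ lies in $I_1^-(b) \subset W_1$. Its preimage under $F$ is a timelike curve in $W$ that starts outside $J_2^-(y)$, so it avoids $J_2(y)$. Hence $\gamma_{a'',b''} \subset Z_y$. Lemma \ref{lemma_vanishing} now gives $x \notin S$.
\end{proof}

\begin{lemma} \label{lemma_one_point}
The set $S^- \cap S^+$ contains at most one point.
\end{lemma}

\begin{proof}
Let $x \in S^- \cap S^+$ and $\abs{z} \leq r'$, and take $a'$ and $b'$ as in choice (3). Since $\gamma_{a',b'}$ is null, the relation $a' \ll_1 b'$ does not hold. Since $x \in S^+$, we have $y \leq_2 b'$. If $\varphi_x(z) < \psi_y(z)$, then
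\[
F^{-1}(a') \ll_2 y \leq_2 b',
\]
and Lemma \ref{lemma_order} gives $a' \ll_1 b'$, a contradiction. As $x \in S^-$, we conclude that $\varphi_x = \psi_y$ on $\{ \abs{z} \leq r' \}$. By Lemma \ref{lemma_segment}(b), this determines $x$.
\end{proof}

\begin{lemma} \label{lemma_closed}
The set $C = S \cap (W_1 \cup S^-)$ is closed in $M$, and $t$ is bounded above on it. If $C'$ is the closure of $S \setminus C$, then $C \cap C' \subset (S^- \cap S^+) \setminus W_1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation} \label{localization}
x \in \overline{U} \setminus W_1, \quad \varphi_x \leq \varphi_{p_1} \text{ on } \{ \abs{z} \leq r \} \quad \Longrightarrow \quad x = p_1.
\end{equation}
By \eqref{known_parts}, such a point $x$ is not in $I_1^-(b)$. The set $\p J_1^-(b)$ is a smooth null hypersurface near $p_1$. Since $U$ is small, this hypersurface contains a point $x'$ near $p_1$ with $x' = x$ or $x' \ll_1 x$. The generator through $x'$ meets $H$ at a point $(\varphi_b(z),z)$ with $\abs{z} < r$. Thus
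\[
\varphi_b(z) \leq \varphi_{x'}(z) \leq \varphi_x(z) \leq \varphi_{p_1}(z).
\]
By choice (1) we have $z = 0$, and equality holds throughout. Hence $x = x' \in \gamma$. If $x$ came after $p_1$ on $\gamma$, then $\varphi_x(z) > \varphi_{p_1}(z)$ for $z \neq 0$, since a broken null geodesic joins chronologically related points. So $x \leq_1 p_1$, and \eqref{known_parts} gives $x = p_1$.

By \eqref{localization} and compactness, $\overline{S^-} \subset W_1 \cup U'$ when $y$ is close to $p$. Next, Lemma \ref{lemma_vanishing} gives
\begin{equation} \label{S_in_W}
S \cap W_1 \subset F(J_2^-(y) \cap W).
\end{equation}
By Lemma \ref{lemma_p1}, there is an open neighborhood $U_2$ of $p$ with $F(U_2 \cap W) \subset U'$. By \eqref{p_minimal}, for $y$ close to $p$ the set $(J_2^-(y) \setminus U_2) \cap \{ t \geq 0 \}$ is a compact subset of $W$. So $S \cap W_1$ lies in the union of $M_-$, $U'$ and a compact subset of $W_1$. This shows that $t$ is bounded above on $C$, and that every limit point of $C$ outside $W_1$ lies in $\overline{U'} \subset U$.

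By \eqref{S_in_W}, \eqref{psi} and Lemma \ref{lemma_match}, we also have $S \cap W_1 \cap U \subset S^-$. Thus $C \cap U = S \cap S^-$, which is closed in $U$. It follows that $C$ is closed.

Finally, let $x \in C \cap C'$. Since $W_1$ is open, $x \notin W_1$, and so $x \in S^-$. The point $x$ is a limit of points of $(S \cap U) \setminus S^-$. These lie in $S^+$ by Lemma \ref{lemma_split}, so $x \in S^+$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_key}]
By Lemmas \ref{lemma_one_point} and \ref{lemma_closed}, the set $C \cap C'$ is empty or consists of one point $x_0 \in U \setminus M_-$. Let $O$ be empty in the first case. In the second case, let $O$ be an arbitrarily small open neighborhood of $x_0$. The closed sets $C \setminus O$ and $C' \setminus O$ are disjoint. Choose a smooth function $\chi$ equal to $0$ near the first and to $1$ near the second.

Then $\chi = \chi_0$ near $S \cap \{ \abs{t} \geq R \}$ when $R$ is large. For $u \in \cS$, the support of $(\chi - \chi_0) u$ therefore meets $S$ in a compact set. Since $P_1 u_y = 0$, it follows that $u_y(P_1((\chi - \chi_0) u)) = 0$. By \eqref{uy_represents},
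\[
Tu(y) = u_y([P_1,\chi] u).
\]
The function $\chi$ is locally constant near $S \setminus O$. So $Tu(y) = 0$ whenever $u$ vanishes near $\overline{O}$. The functional $u \mapsto Tu(y)$ is not zero, and therefore the point $x_0$ exists.

Regard this functional as a distribution acting on the Cauchy data of $u$ on the slice $\{ t = t(x_0) \}$. By finite speed of propagation it is supported at $x_0$. It is thus a finite linear combination of derivatives of the Cauchy data at $x_0$. By energy estimates for the two equations and the Sobolev embedding, it is bounded on $H^m \times H^{m-1}$, where $m = \lfloor n/2 \rfloor + 1$. Since $m - 1 \leq n/2$, the only such combinations are the multiples of $u \mapsto u(x_0)$. Hence $x_0$ is a partner of $y$.
\end{proof}

\section{Recovery of the metric} \label{sec_recovery}

\begin{proof}[Proof of Theorem \ref{thm_uc}]
Let $V$ and $P_2$ be as in Definition \ref{def_rigid}. By Definition \ref{def_obs}(a) and Proposition \ref{prop_main}, the maximal match $(W,F)$ satisfies $V \subset W$ and $F|_V = \id$. By Lemma \ref{lemma_match}, $F$ restricts to a diffeomorphism from $M_- \cup I_2^-(V)$ onto $M_- \cup I_1^-(V)$. By Lemma \ref{lemma_conformal}, $F$ and $c$ are smooth and satisfy \eqref{gauge}. Since $g_1 = g_2$ in $M_- \cup V$, we have $c = 1$ there.
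\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_generic}]
We give $\cP$ the topology of locally uniform convergence of all derivatives. We will show that the non-rigid operators lie in an $F_{\sigma}$ set containing no real-analytic operator. This suffices. Indeed, the set is also $F_{\sigma}$ in the Whitney topology. In both topologies $\cP$ and $\cP_0$ are Baire spaces, and the analytic operators are dense in them \cite[Chapter 2]{Hi}.

Fix a countable basis of relatively compact open subsets of $M$, and a countable $C^1$-dense set of smooth curves $[0,1] \to M$. Let $V$ be a finite union of basis sets, and let $\mu$ be one of the curves, lying in $V$ and starting in $M_-$. Choose $R > 2$ with $\overline{V} \subset \{ \abs{t} < R \}$.

Let $\mathcal{K}$ be the space of operators on the slab $\{ \abs{t} \leq R \}$ that have $C^{k_0,1}$ coefficients and spacelike slices, with the $C^{k_0}$ topology. This space is $\sigma$-compact and contains the restrictions of all smooth operators. Let $\mathcal{X} \subset \cP \times \mathcal{K}$ be the set of pairs $(P_1,P_2)$ such that
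\begin{enumerate}
\item[(i)] $\mu$ is $g_1$-timelike, and $V$ satisfies Definition \ref{def_obs}(b) for $g_1$;
\item[(ii)] $P_1 = P_2$ in the part of $M_- \cup V$ that lies in the slab, and $L_{V,1} = L_{V,2}$.
\end{enumerate}
Condition (ii) is closed. Condition (i) is open. To see this, note that by compactness of $\Sigma$, finitely many deformations and their small displacements account for all points of $\{ t = t_0 \}$. These remain timelike for nearby metrics. For a pair in $\mathcal{X}$, we extend $P_2$ by $P_1$ for $t < -R$, and in any admissible $C^{k_0}$ way for $t > R$. The latter choice plays no role.

Call a pair in $\mathcal{X}$ \emph{good} if it has a match with $I_2^-(\mu(1)) \subset W$ and $F \circ \mu = \mu$ on $[0,1)$. We claim that the good pairs form a closed subset of $\mathcal{X}$. Let $(P_1^i,P_2^i)$ be good pairs, with maps $T_i$, $F_i$ and factors $c_i$, converging to $(P_1,P_2) \in \mathcal{X}$. For $u \in \cS$, let $u^i$ be the solution of $P_1^i u^i = 0$ with the same Cauchy data as $u$ at $t = -1$. Then $u^i \to u$ and $T_i u^i \to Tu$ in $C^1$ on the slab.

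Let $Q$ be a compact subset of $I_2^-(\mu(1)) \cap \{ t \geq -1 \}$. For large $i$ the map $F_i$ is defined near $Q$, and by Lemma \ref{lemma_match} it maps $Q$ into the slab. We have
\begin{equation} \label{approx_match}
T_i u^i = c_i \, u^i \circ F_i.
\end{equation}
Near each point of $Q$ some function $Tu$ is nonzero, and the corresponding $u^i$ are uniformly bounded. So $c_i$ is bounded below on $Q$. Cover the slab by finitely many solution charts. Applying \eqref{approx_match} to the functions $w_0$ of these charts shows that $c_i$ is bounded above. Differentiating
\[
(w_l^i/w_0^i) \circ F_i = T_i w_l^i / T_i w_0^i, \qquad 1 \leq l \leq n+1,
\]
then shows that $dF_i$ is bounded on $Q$. By the Arzel\`a--Ascoli theorem, a subsequence of $F_i$ converges locally uniformly in $M_- \cup I_2^-(\mu(1))$. By \eqref{approx_match} the limit is a match, and it fixes $\mu([0,1))$. This proves the claim.

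The pairs in $\mathcal{X}$ that are not good thus form a locally closed subset of the metrizable space $\cP \times \mathcal{K}$, and hence an $F_{\sigma}$ set. Since $\mathcal{K}$ is $\sigma$-compact, the projection $\mathcal{B}_{V,\mu}$ of this set to $\cP$ is also $F_{\sigma}$. By Proposition \ref{prop_main} with $k = k_0$, it contains no analytic operator.

Now let $P_1$ lie outside the countably many sets $\mathcal{B}_{V,\mu}$. Let $\widetilde{V}$ be an observation set for $g_1$, and let $P_2$ be as in Definition \ref{def_rigid}. Let $\mu$ be any of our curves that is timelike, lies in $\widetilde{V}$ and starts in $M_-$. By compactness, (i) and (ii) hold for some finite union $V \subset \widetilde{V}$ of basis sets containing $\mu$. So the pair is good for $\mu$. By Definition \ref{def_obs}(a), the points $\mu(s)$, $s < 1$, of such curves are dense in $\widetilde{V}$. The maximal match is defined at these points and fixes them. Its domain is a past set and $\widetilde{V}$ is open, so it is defined and equal to the identity in all of $\widetilde{V}$. We conclude as in the proof of Theorem \ref{thm_uc}.
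\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dn}]
The set $V = \R \times (\Sigma \setminus \overline{\Omega})$ is an observation set, and $I_j^-(V) = M$ for $j = 1,2$. Let $\phi \in C_c^{\infty}(V)$ and $u_1 = G_1^+ \phi$. Let $u_2$ solve $\Box_{g_2} u_2 = 0$ in $\R \times \Omega$, vanish in the far past, and have the same boundary values as $u_1$. Since $\Lambda_{g_1} = \Lambda_{g_2}$, the normal derivatives agree as well. The function equal to $u_2$ inside the cylinder and to $u_1$ outside is therefore $G_2^+ \phi$. Hence $L_{V,1} = L_{V,2}$. Rigidity gives a diffeomorphism $F$ of $M$ with $g_2 = F^* g_1$ and $F|_V = \id$. It restricts to the required map.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lemma_kernel}]
The first claim is finite speed of propagation. Let $x$ and $x'$ be joined by a null geodesic. Let $w_h$, $h \to 0$, be a Gaussian beam along it \cite{Ra}, supported in an arbitrarily thin tube. It has energy of size one near $x$, and $P_j w_h \to 0$ in $L^2$ on bounded time intervals. The construction uses finitely many derivatives of the coefficients. Let $\chi(t)$ pass from $0$ to $1$ in a short interval around $t(x')$. Then $\phi_h = [P_j,\chi] w_h$ is supported near $x'$. By the energy estimate, $E_j \phi_h - w_h \to 0$ in the energy norm. So $E_j \phi_h$ does not vanish identically near $x$ when $h$ is small.
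\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_tube}]
Let $d(\sigma)$ be the distance from $\lambda_{\sigma}$ to $\supp(w)$. This function is continuous and $d(0) \geq \eps$. It is enough to show that it takes no value in $(0,\eps)$.

Suppose that $0 < d(\sigma) < \eps$, and that the distance is attained at $x' \in \lambda_{\sigma}$ and $x \in \supp(w)$. Then $x'$ is not an endpoint of the curve. The solution $w$ vanishes in the ball of radius $d(\sigma)$ around $x'$, and $x$ lies on the boundary of this ball. Since $x'$ minimizes the distance to $x$ along the curve, the radius from $x'$ to $x$ is orthogonal, in the Riemannian metric, to a convex combination of the two one-sided tangents at $x'$. This combination is uniformly timelike. Its Riemannian parallel translate to $x$ is tangent to the sphere, and it is timelike if $\eps$ is small. The sphere is thus a timelike hypersurface near $x$. Property (UC) gives $x \notin \supp(w)$, a contradiction.
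\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_segment}]
The segment $\gamma$ lies in the interior of an achronal null geodesic. Hence no two of its points are conjugate, and each subsegment is the only causal curve between its endpoints \cite{BEE}. Consider the compact set of initial vectors of the subsegments, parametrized by $[0,1]$ in either direction and including the constant ones. The map that sends a vector to the two endpoints of its geodesic is injective on this set and has invertible differential there. It is therefore a diffeomorphism near this set, and its inverse defines $\gamma_{x,x'}$.

Suppose that $x_i \leq_1 x_i'$ converge to points $x,x' \in \gamma$. By global hyperbolicity they are joined by maximizing causal geodesics, which are timelike if $x_i \ll_1 x_i'$. Any limit of these is a causal geodesic from $x$ to $x'$, so it is the subsegment of $\gamma$. The maximizers thus equal $\gamma_{x_i,x_i'}$ for large $i$. This proves (a) when $N$ is small.

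Let $\Gamma(a',x)$ be the Lorentzian square of the initial vector of $\gamma_{a',x}$. For $a'$ near $a$ and $x$ near $p_1$ or $b$, the differential $d_{a'} \Gamma$ is close to a nonzero multiple of $\dot{\gamma}^{\flat}$. In particular $\p_v \Gamma \neq 0$, and the equation $\Gamma = 0$ defines $\varphi_x$. The graph of $\varphi_x$ is a spacelike surface of codimension two. The null geodesics normal to it and close to $\gamma$ all pass through $x$. Their initial directions are determined by the $1$-jet of $\varphi_x$. Two distinct such geodesics meet at most once near $p_1$, so $\varphi_x$ determines $x$. This proves (b).

Since $p_1 \leq_1 b$, we have $\varphi_b \geq \varphi_{p_1}$, with equality at $z = 0$. Suppose that $\theta \neq 0$ is in the kernel of the Hessian of $\varphi_b - \varphi_{p_1}$ at $0$. Consider the normal null geodesics of the two graphs over the line $z = s\theta$. The two families have the same first variation at $s = 0$. This variation is a Jacobi field that is not tangent to $\gamma$ at $a$, but is tangent to $\gamma$ at both $p_1$ and $b$. Subtracting an affine multiple of $\dot{\gamma}$ shows that $p_1$ and $b$ are conjugate. This contradiction proves (c).
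\end{proof}

\end{document}
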